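# Counting and random sampling of solutions of random 2-SAT formulas up to the satisfiability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic algorithm that approximates the number of solutions of a 2-CNF formula, and a randomised algorithm that returns an exactly uniform solution. With high probability both run in polynomial time on a random formula with $n$ variables and $\alpha n$ clauses, for every $\alpha$ below the satisfiability threshold $1$. To our knowledge, such algorithms were previously available only until the giant component emerges, at $\alpha=1/2$. The same algorithms reach the satisfiability threshold of *every* model whose clauses are independent, identically distributed and have unbiased signs, whatever the distribution of the pairs of variables. The proof rests on a spatial mixing property that holds on average over the signs.

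## 1 Introduction.

A 2-CNF formula is a conjunction of clauses, each of them a disjunction of two literals. Its satisfiability can be decided in linear time [4]. Counting its solutions is $\#P$-complete [22], and even approximate counting and almost uniform sampling are NP-hard, since the solutions of $\bigwedge_{uv\in E}(\neg u\vee\neg v)$ are the independent sets of a graph [9].

A uniformly random formula with $n$ variables and $\alpha n$ clauses is satisfiable with high probability (w.h.p.) if $\alpha<1$, and unsatisfiable w.h.p. if $\alpha>1$ [8, 15]. A basic question about random constraint satisfaction problems is how close to the satisfiability threshold one can count and sample in polynomial time. We settle it for 2-SAT, in the following general model.

**Definition A** *Let $V$ be a set of $n\ge2$ Boolean variables and let $\mathcal D$ be a probability distribution on the two-element subsets of $V$. The formula $F(\mathcal D,m)$ has $m$ independent clauses. Each is formed by drawing a pair from $\mathcal D$ and negating each of its two variables independently with probability $1/2$. For uniform $\mathcal D$ we write $F(n,m)$.*

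The distribution $\mathcal D$ may depend on $n$ in any way. It can describe power-law frequencies of the variables [3], communities or an underlying geometry.

**Formulas as spin systems.** Our recursions change the weights of the variables, so we work with weighted formulas from the start.

**Definition B** *A weighted formula $\Phi$ is a list of clauses, each on two distinct variables, with rational activities $a_x(0),a_x(1)>0$ for every variable $x$ and a rational penalty $b_c\in[0,1]$ for every clause $c$. An assignment $\sigma\in\{0,1\}^V$ has weight*
$$\prod_{x\in V}a_x(\sigma(x))\prod_{c\text{ violated by }\sigma}b_c .$$
*The total weight is $Z(\Phi)$. When $Z(\Phi)>0$, the Gibbs measure $\mu_\Phi$ is the distribution proportional to the weights. A clause is hard if $b_c=0$, and $\Phi$ is soft if it has no hard clause.*

With all activities $1$ and all clauses hard, $Z(\Phi)$ is the number of solutions and $\mu_\Phi$ is uniform on them. We write $s\ge n+m$ for the bit length of $\Phi$, using names of fixed length for the literals.

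The *graph* of $\Phi$ is the multigraph on $V$ with one edge for each clause. We say that $\Phi$ has *random signs* if its graph, activities and penalties are fixed, while the signs of all occurrences of variables are independent and uniform.

### 1.1 Our work and related work.

**Previous work.** For $\alpha<1/2$, the components of the graph of $F(n,\alpha n)$ are w.h.p. trees or unicyclic, and dynamic programming counts and samples exactly. For $\alpha>1/2$ the graph has linear treewidth [19], and this method takes exponential time.

Montanari and Shah [20] approximated the *logarithm* of the partition function of random $k$-SAT at positive temperature. For $k=2$ their result reaches $\alpha\approx0.58$. Achlioptas et al. [1] determined the limit of $n^{-1}\log Z$ for random 2-SAT for all $\alpha<1$, and showed that Belief Propagation approximates typical marginals. This gives $Z$ within a factor $e^{o(n)}$. Chatterjee et al. [5] proved that $\log Z$ has Gaussian fluctuations of order $\sqrt n$, so a formula depending only on $n$ and $m$ cannot approximate $Z$ within a constant factor.

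For large $k$, Galanis, Goldberg, Guo and Yang [13] gave an approximation scheme for $Z$ itself. Chen, Lonkar, Wang, Yang and Yin [7] reached density $2^k/\mathrm{poly}(k)$, and He, Li and Yang [17] recently gave a faster sampler. To our knowledge, none of these results gives an approximation scheme for $Z$, or a sampler with small total variation error, for $k=2$ at any density in $(1/2,1)$.

For non-uniform random 2-SAT, the satisfiability threshold has been studied for product distributions by Friedrich and Rothenberger [12], and for kernel models by Hladký and Savický [18], whose criterion is spectral.

**Our work.** We construct a deterministic algorithm Count and a randomised algorithm Sample. Both are correct on every input. For $\varepsilon\in(0,1)$, Count returns a number between $e^{-\varepsilon}Z(\Phi)$ and $e^{\varepsilon}Z(\Phi)$. If $Z(\Phi)>0$, the output of Sample has distribution exactly $\mu_\Phi$. The randomness of the input matters only for their running time.

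**Theorem A** *For all $\delta,\eta\in(0,1]$ there is a constant $C$ with the following property. Suppose that $F(\mathcal D,\lceil(1+\delta)m\rceil)$ is satisfiable with probability at least $\eta$. Let $\Phi$ be $F(\mathcal D,m)$, with any activities and penalties fixed in advance. Then, with probability at least $1-2/n$ over $\Phi$, the following hold for all $\varepsilon\in(0,1)$.*

1. *Count takes at most $(s/\varepsilon)^C$ steps.*
2. *Sample takes at most $(s/\varepsilon)^C$ steps with probability at least $1-\varepsilon$.*

The algorithms need not know $\mathcal D$, $\delta$ or $\eta$. The hypothesis forces $m=O(n^2)$, so $s$ is polynomial in $n$ in the unweighted case. Stopping Sample at the stated time gives a sampler with total variation error at most $\varepsilon$. Since $\eta$ is arbitrary, the theorem also covers models whose threshold is coarse.

**Corollary A** *Fix $\alpha<1$ and let $m\le\alpha n$. W.h.p. over $F(n,m)$, for all $\varepsilon\in(0,1)$, the number of solutions can be approximated deterministically within a factor $e^{\pm\varepsilon}$, and a solution can be sampled within total variation distance $\varepsilon$ of uniform, in time $(n/\varepsilon)^{O(1/(1-\alpha))}$.*

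The weights also let us solve an optimisation problem that contains minimum vertex cover in the worst case.

**Corollary B** *Under the hypothesis of Theorem A, fix nonnegative integer costs for the literals, bounded by a polynomial in $n$. There is a randomised polynomial-time algorithm that w.h.p. finds a solution of $F(\mathcal D,m)$ of exactly minimum cost, or reports correctly that there is no solution.*

Some assumption on the signs is necessary. If all literals are negative, the formula is always satisfiable and can encode the independent sets of any graph. Our exponent grows as the threshold is approached, and we make no claim about the critical window $m=(1+o(1))n$.

Our starting point is the method of Efthymiou and Spirakis [11] for colourings of $G_{n,d/n}$. They assign the vertices one at a time, using marginals computed to depth $O(\log n)$. Disagreement at a vertex is bounded by a linear combination of the disagreements at its children. This recursion may expand at some vertices, but it contracts *in expectation over the instance*, and Markov's inequality completes the argument.

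We take the expectation over the signs. A clause then transmits, on average, at most half of the uncertainty that reaches it. Unit propagation also crosses a clause with probability one half. This common factor is why the algorithms reach the satisfiability threshold.

The factor one half on a Galton–Watson tree is due to [1]. We show that it holds on the self-avoiding-walk tree of Weitz [23], for every graph and at every depth. Counting self-avoiding paths in that tree follows [21].

For sampling we cannot simply fix the variables in turn as in [11], because their values would be correlated with the remaining signs. We instead insert the variables in turn and repair the current assignment. Insertion with repair was developed by Efthymiou [10]; see also [14]. Our repair is an algorithmic form of the recursive couplings of [16, 6]. Refining a marginal only when a random number requires it is in the spirit of [2].

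The last ingredient is a structural result, valid for arbitrary $\mathcal D$. It bounds the number of paths in the graph using only the fact that a slightly denser formula has a chance of being satisfiable.

### 1.2 Further Definitions (Paths and Enclosures)

**Definition C** *For a multigraph $G$, let $P_j(G,x)$ be the number of paths with $j$ edges that start at $x$ and repeat no vertex. Parallel edges give different paths, and $P_0(G,x)=1$. For $\gamma\in[1/2,1)$ put*
$$P_j(G)=\sum_xP_j(G,x),\qquad \Lambda_\gamma(G)=\sum_{j\ge0}(2\gamma)^{-j}P_j(G).$$

If the edges at $x$ lead to $y_1,\dots,y_d$, listed with multiplicity, then
$$P_{j+1}(G,x)=\sum_{i=1}^dP_j(G-x,y_i).\tag{1}$$

Let $\Phi$ be soft and let $x$ be a variable. Write $R(\Phi,x)=\mu_\Phi(x=1)/\mu_\Phi(x=0)$. Let $c_1,\dots,c_d$ be the clauses containing $x$, in the order of the list, with penalties $b_1,\dots,b_d$. Let $\tau_i\in\{0,1\}$ be the value of $x$ that falsifies its literal in $c_i$. Let $\ell_i$ be the other literal of $c_i$, and $y_i$ its variable. When $x=\xi$, the clause $c_i$ contributes the factor
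$$\varphi_i^\xi=\begin{cases}b_i&\text{if }\xi=\tau_i\text{ and }\ell_i\text{ is false},\\1&\text{otherwise.}\end{cases}$$
This is a positive function of $y_i$, so it can be absorbed into the activities of $y_i$.

**Definition D** *For $0\le i\le d$, the formula $\Phi^{(i)}$ is obtained by deleting $x$ and $c_1,\dots,c_d$, and absorbing the factors $\varphi_1^1,\dots,\varphi_i^1,\varphi_{i+1}^0,\dots,\varphi_d^0$. For $1\le i\le d$, the formula $\Psi_i$ is obtained in the same way, with the $i$-th factor omitted. Put*
$$q_i=\mu_{\Psi_i}(\ell_i\text{ is false}),\qquad g_i=1-(1-b_i)q_i\in[b_i,1].$$

We shall repeatedly use the fact that **$\Psi_i$ does not depend on the sign of $\ell_i$.**

Define
$$g_b^+(R)=\frac{b+R}{1+R},\qquad g_b^-(R)=\frac{1+bR}{1+R}.$$
Then $g_i=g^{\pm}_{b_i}(R(\Psi_i,y_i))$, where the sign is that of $\ell_i$. The next lemma is Weitz's recursion [23] in our notation.

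**Lemma A** *The measures $\mu_{\Phi^{(0)}}$ and $\mu_{\Phi^{(d)}}$ are the laws under $\mu_\Phi$ of the variables other than $x$, given $x=0$ and $x=1$ respectively. Moreover,*
$$R(\Phi,x)=\frac{a_x(1)}{a_x(0)}\prod_{i=1}^dg_i^{\,2\tau_i-1}.\tag{2}$$

**Proof:** The first statement follows from the definition, which also gives
$$R(\Phi,x)=\frac{a_x(1)Z(\Phi^{(d)})}{a_x(0)Z(\Phi^{(0)})}.$$
If $\tau_i=1$, then $\Phi^{(i-1)}=\Psi_i$ and $Z(\Phi^{(i)})=g_iZ(\Psi_i)$. If $\tau_i=0$, then $\Phi^{(i)}=\Psi_i$ and $Z(\Phi^{(i-1)})=g_iZ(\Psi_i)$. Multiplying the ratios $Z(\Phi^{(i)})/Z(\Phi^{(i-1)})$ gives (2). ◇

For an interval of positive numbers, write $\operatorname{wd}[u,v]=\log(v/u)$.

**Definition E (Enclosures.)** *For $L\ge1$, the interval $I_L(\Phi,x)$ is the range of the right-hand side of (2) as each $g_i$ ranges over*
$$J_{L,i}=\begin{cases}[b_i,1]&\text{if }L=1,\\ g_{b_i}^{\pm}\big(I_{L-1}(\Psi_i,y_i)\big)&\text{if }L\ge2.\end{cases}$$
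*Its width is $W_L(\Phi,x)=\operatorname{wd}I_L(\Phi,x)=\sum_i\operatorname{wd}J_{L,i}$.*

By induction, $g_i\in J_{L,i}$ and $R(\Phi,x)\in I_L(\Phi,x)$. Each recursive call removes a variable, so these intervals are single points when $L\ge n$.

### 1.3 Structure of the remaining paper.

Section 2 states two properties of random formulas, describes the algorithms and states their guarantees. Section 3 proves spatial mixing and analyses the repair process. Section 4 bounds the number of paths. Section 5 proves the guarantees and deduces Theorem A and its corollaries.

The dependencies are as follows. Theorem C uses Lemma B. Lemma C uses Lemma A, and Lemma D uses Theorem C. Theorem B uses Lemma F, which uses Lemma E; these three do not involve the algorithms. Theorem D uses Lemmas A and C. Theorem E uses Lemmas C and D and the proof of Theorem D. Theorem A follows from Theorems B and E.

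## 2 Statement of results.

### 2.1 Properties of the random formula.

The first property concerns the graph. Below the satisfiability threshold, the number of paths grows at a rate strictly less than two.

**Theorem B** *For all $\delta,\eta\in(0,1]$ there are $\gamma\in[1/2,1)$ and $C_0$ such that the following holds. If $F(\mathcal D,\lceil(1+\delta)m\rceil)$ is satisfiable with probability at least $\eta$, then $m\le C_0n^2$, and the graph $G$ of $F(\mathcal D,m)$ satisfies $E[\Lambda_\gamma(G)]\le n^{C_0}$.*

The second property is spatial mixing. It holds on every graph.

**Theorem C** *Let $\Phi$ have random signs, graph $G$, and all penalties at least $e^{-B}$. For every variable $x$ and every $L\ge1$,*
$$E[W_L(\Phi,x)]\le 2B\cdot2^{-L}P_L(G,x).$$
*The same bound holds conditionally on the signs of the occurrences of $x$.*

The activities do not enter this bound, and the penalties enter only through their logarithm. We can therefore replace hard clauses by clauses with exponentially small penalties.

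### 2.2 Our Algorithms

Both algorithms first test whether the hard clauses are satisfiable. If they are not, they report $Z(\Phi)=0$. Otherwise they form a soft formula $\Phi^*$ by replacing each zero penalty with
$$b^*=4^{-n-1}\prod_x\frac{\min_\xi a_x(\xi)}{\max_\xi a_x(\xi)}\prod_{c:\,b_c>0}b_c .$$
This number does not depend on the signs, and it has bit length $O(s)$.

Order the variables as $x_1,\dots,x_n$. Let $\Phi_t$ be the subformula of $\Phi^*$ induced on $x_1,\dots,x_t$, with $Z(\Phi_0)=1$. For $\xi\in\{0,1\}$, obtain $\Phi_{t,\xi}$ from $\Phi_t$ by deleting the clauses satisfied by setting $x_t=\xi$. Put
$$r_{t,1}=a_{x_t}(0)\,R(\Phi_{t,1},x_t),\qquad r_{t,0}=\frac{a_{x_t}(1)}{R(\Phi_{t,0},x_t)}.$$
Section 5 shows that
$$Z(\Phi^*)=\prod_{t=1}^n(r_{t,0}+r_{t,1}),\qquad \mu_{\Phi_t}(x_t=\xi)=\frac{r_{t,\xi}}{r_{t,0}+r_{t,1}}.\tag{3}$$

**Count**$(\Phi,\varepsilon)$

1. **If** $\varepsilon<2^{-n}$, enumerate all assignments and **return** $Z(\Phi)$.
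2. **For** $L=1,2,\dots$
   - Substitute the intervals $I_L(\Phi_{t,\xi},x_t)$ into (3), obtaining an interval $[z,z']$ that contains $Z(\Phi^*)$.
   - **If** $z'\le(1+\varepsilon/2)z$, **return** $z$.

The sampler uses a recursive process that changes one variable and repairs the others. Its notation is that of Definition D.

**Flip**$(\Phi,x,\sigma)$

1. Set $\xi:=\sigma(x)$ and remove $x$ from $\sigma$.
2. **For** $i=1,\dots,d$ if $\xi=0$, or **for** $i=d,\dots,1$ if $\xi=1$:
   - **If** $\tau_i\ne\xi$ and $\ell_i$ is false in $\sigma$, then with probability $1-b_i/g_i$ set $\sigma:=\mathrm{Flip}(\Psi_i,y_i,\sigma)$.
   - **If** $\tau_i=\xi$ and $\ell_i$ is true in $\sigma$, then with probability $1-g_i$ set $\sigma:=\mathrm{Flip}(\Psi_i,y_i,\sigma)$.
3. **Return** $\sigma$ extended by $\sigma(x)=1-\xi$.

**Sample**$(\Phi)$

1. Let $\sigma$ be the empty assignment.
2. **For** $t=1,\dots,n$:
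   - Choose $\xi\in\{0,1\}$ with probability $r_{t,\xi}/(r_{t,0}+r_{t,1})$.
   - Extend $\sigma$ by $\sigma(x_t)=1-\xi$, and set $\sigma:=\mathrm{Flip}(\Phi_{t,\xi},x_t,\sigma)$.
3. **If** $\sigma$ satisfies the hard clauses of $\Phi$, **return** it. Otherwise start again.

**Tossing the coins.** The probabilities above need not be computed exactly. To toss a coin with probability $p$, take a fresh uniform $u\in[0,1]$ whose binary digits are generated on demand. At level $L=1,2,\dots$, use the level-$L$ enclosures to compute an interval containing $p$. The first $L$ digits of $u$ give an interval containing $u$. Stop when the two intervals are disjoint, and report whether $u<p$. This procedure halts almost surely and has exactly the required distribution.

The next two theorems concern accuracy and efficiency.

**Theorem D** *On every weighted formula, Count returns a number between $e^{-\varepsilon}Z(\Phi)$ and $e^{\varepsilon}Z(\Phi)$. If $Z(\Phi)>0$, Sample halts almost surely and its output has distribution $\mu_\Phi$.*

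**Theorem E** *There is an absolute constant $c$ with the following property. Let $\Phi$ have random signs and graph $G$, let $\gamma\in[1/2,1)$, and put*
$$T(\varepsilon)=\big(s\,\Lambda_\gamma(G)/\varepsilon\big)^{c/(1-\gamma)}.$$
*With probability at least $1-1/n$ over the signs, for all $\varepsilon\in(0,1)$, Count takes at most $T(\varepsilon)$ steps, and Sample takes at most $T(\varepsilon)$ steps with probability at least $1-\varepsilon$.*

## 3 Spatial mixing.

### 3.1 Averaging over one sign - How to prove Theorem C.

The two possible signs of a literal share the width of the incoming interval between them.

**Lemma B** *For every $b\in(0,1]$ and every closed interval $I\subset(0,\infty)$ of finite length,*
$$\operatorname{wd}g_b^+(I)+\operatorname{wd}g_b^-(I)\le\operatorname{wd}I.$$

**Proof:** Let $I=[u,v]$. The function $g_b^+$ is nondecreasing and $g_b^-$ is nonincreasing. Hence the left-hand side equals $h(v)-h(u)$, where
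$$h(R)=\log\frac{g_b^+(R)}{g_b^-(R)}=\log\frac{b+R}{1+bR}.$$
Since $h'(R)\le1/(b+R)\le1/R$, it is at most $\log(v/u)$. ◇

**Proof of Theorem C:** We prove the conditional statement, for all formulas at once, by induction on $L$. For $L=1$,
$$W_1(\Phi,x)=\sum_i\log(1/b_i)\le Bd=BP_1(G,x).$$

Let $L\ge2$ and fix $i$. Condition on every sign except that of $\ell_i$. This determines $\Psi_i$, and hence $I_{L-1}(\Psi_i,y_i)$. Averaging over the remaining sign with Lemma B, and then over the other random signs, gives
$$E[\operatorname{wd}J_{L,i}]\le\tfrac12E[W_{L-1}(\Psi_i,y_i)].$$

To bound the right-hand side, condition instead on all the signs in $c_1,\dots,c_d$. The activities of $\Psi_i$ are then fixed, while the signs of its clauses are still independent and uniform. Thus $\Psi_i$ has random signs and graph $G-x$, and the induction hypothesis applies. By (1),
$$E[W_L(\Phi,x)]\le\frac12\sum_i2B\,2^{-(L-1)}P_{L-1}(G-x,y_i)=2B\,2^{-L}P_L(G,x).\qquad\Diamond$$

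**Remark.** The formulas $\Psi_1,\dots,\Psi_d$ share their clauses, so their widths may be strongly dependent. The proof combines them only through linearity of expectation. For this reason cycles need no separate treatment.

### 3.2 The process Flip and its disagreements.

For soft $\Phi$, define recursively
$$N(\Phi,x)=1+\sum_iq_iN(\Psi_i,y_i),\qquad U_L(\Phi,x)=W_L(\Phi,x)+\sum_iq_iU_L(\Psi_i,y_i).\tag{4}$$

**Lemma C** *Suppose that $\sigma$ has distribution $\mu_\Phi(\cdot\mid x=\xi)$. Then $\mathrm{Flip}(\Phi,x,\sigma)$ has distribution $\mu_\Phi(\cdot\mid x=1-\xi)$. The expected number of calls to Flip, including the first, is at most $N(\Phi,x)$. The expected sum of $W_L(\Psi,y)$ over all these calls $\mathrm{Flip}(\Psi,y,\cdot)$ is at most $U_L(\Phi,x)$.*

**Proof:** We use induction on the number of variables. We show that iteration $i$ transforms $\mu_{\Phi^{(i-1)}}$ into $\mu_{\Phi^{(i)}}$ if $\xi=0$, and performs the reverse transformation if $\xi=1$. The first assertion then follows from Lemma A.

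Let $\nu=\mu_{\Psi_i}$, and obtain $\nu'$ from $\nu$ by reweighting with the factor $b_i$ when $\ell_i$ is false. The two measures have the same conditional distributions given $y_i$, and
$$\nu(\ell_i\text{ false})=q_i,\qquad \nu'(\ell_i\text{ false})=\frac{b_iq_i}{g_i},\qquad \nu'(\ell_i\text{ true})=\frac{1-q_i}{g_i}.$$
Iteration $i$ has to replace the factor $\varphi_i^\xi$ by $\varphi_i^{1-\xi}$. There are two cases.

- If $\tau_i\ne\xi$, it has to transform $\nu$ into $\nu'$. The literal $\ell_i$ ends up false with probability $q_i\cdot b_i/g_i$, as required.
- If $\tau_i=\xi$, it has to transform $\nu'$ into $\nu$. The literal $\ell_i$ ends up true with probability $\frac{1-q_i}{g_i}\cdot g_i=1-q_i$, as required.

In both cases, the decision to make a recursive call depends only on $\sigma(y_i)$ and a fresh coin. Given the initial value of $y_i$ and this decision, $\sigma$ is therefore distributed as $\nu$ conditioned on that value. If a call is made, the induction hypothesis shows that its output is distributed as $\nu$ conditioned on the opposite value. So the distribution after the iteration has the correct marginal at $y_i$ and the correct conditional distributions given $y_i$.

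The probability of a call is the difference of the two marginals, namely $q_i-b_iq_i/g_i\le q_i$. Given that it is made, its input satisfies the hypothesis of the lemma. The two expectation bounds follow by induction from (4). ◇

**Lemma D** *Under the hypotheses of Theorem C, also conditionally on the signs of the occurrences of $x$,*
$$E[N(\Phi,x)]\le\sum_{j\ge0}2^{-j}P_j(G,x),\qquad E[U_L(\Phi,x)]\le2B\sum_{j\ge L}2^{-j}P_j(G,x).$$

**Proof:** Reversing the sign of $\ell_i$ replaces $q_i$ by $1-q_i$ and leaves $\Psi_i$ unchanged. Hence
$$E[q_iU_L(\Psi_i,y_i)]=\tfrac12E[U_L(\Psi_i,y_i)].$$
Given the signs in $c_1,\dots,c_d$, the formula $\Psi_i$ has random signs and graph $G-x$. Induction on the number of variables, together with Theorem C, gives
$$E[U_L(\Phi,x)]\le2B\,2^{-L}P_L(G,x)+2B\sum_{j\ge L}2^{-j-1}\sum_iP_j(G-x,y_i).$$
By (1), this is the stated bound. In the same way,
$$E[N(\Phi,x)]\le1+\sum_{j\ge0}2^{-j-1}P_{j+1}(G,x).\qquad\Diamond$$

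## 4 Paths in a satisfiable formula.

In this section all clauses are hard. All matrices are symmetric and nonnegative, with zero diagonal. We write $\rho(A)$ for the spectral radius, and $A\setminus S$ for the matrix with the rows and columns in $S$ deleted. The empty matrix has spectral radius zero.

**Definition F** *In the Poisson formula $\mathcal P(A)$, each of the four clauses on the pair $\{u,v\}$ occurs $\mathrm{Po}(A_{uv}/2)$ times, independently over all clauses.*

The union of independent copies of $\mathcal P(A)$ and $\mathcal P(A')$ is distributed as $\mathcal P(A+A')$.

A clause $\ell\vee\ell'$ gives the implications $\neg\ell\to\ell'$ and $\neg\ell'\to\ell$. A literal *reaches* itself and every literal obtainable from it by a chain of implications. It *fails* if it reaches both literals of some variable. If both literals of one variable fail, the formula is unsatisfiable.

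### 4.1 The case of a single variable.

**Lemma E** *Let $\theta\in(0,1]$ and $\rho(A)\ge1+\theta$. There is a variable $x$, determined by $A$, such that both $x$ and $\neg x$ fail in $\mathcal P((1+\theta)A)$ with probability at least $\theta^4/64$.*

**Proof:** Let $f\ge0$ be an eigenvector for $\rho(A)$, scaled so that its largest entry is $f(x)=1$. Consider the branching process in which an individual of type $u$ has $\mathrm{Po}(A_{uv})$ children of type $v$, independently over $v$. Let $\pi_j(u)$ be the probability that it survives for $j$ generations, starting from type $u$. Then $\pi_0=1$ and
$$\pi_{j+1}(u)=1-\exp\big(-(A\pi_j)(u)\big).$$
The inequality $1-e^{-y}\ge y/(1+y)$ gives $1-e^{-(1+\theta)z}\ge z$ for $0\le z\le\theta/2$. By induction, $\pi_j\ge(\theta/2)f$ for all $j$. So the process started from $x$ survives forever with probability at least $\theta/2$.

Now explore $\mathcal P(A)$ from a fixed literal $\ell_x$ of $x$. Each discovered variable $u$ receives one literal $\ell_u$ and is processed once. When processing $u$, examine the two clauses $\neg\ell_u\vee v$ and $\neg\ell_u\vee\neg v$ for each undiscovered $v$. At least one is present with probability $1-e^{-A_{uv}}$. In that case discover $v$, and let $\ell_v$ be a literal implied by such a clause. No pair is examined twice. Let $X$ be the final set of discovered variables, and put $H=\sum_{u,v\in X}A_{uv}$, summed over ordered pairs.

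We complete the exploration tree to the branching process by giving extra children to each $u\in X$.

- If $v$ had been discovered before $u$ was processed, add $\mathrm{Po}(A_{uv})$ children of type $v$.
- If $v$ was discovered from $u$, add $Y-1$ children of type $v$, where $Y$ is $\mathrm{Po}(A_{uv})$ conditioned to be positive.

These choices are independent, and each extra child starts an independent branching process. In either case the probability of adding no child of type $v$ is at least $e^{-A_{uv}}$. If no extra child is added anywhere, the process is finite. Therefore
$$E[1-e^{-H}]\ge\theta/2.$$

Add an independent copy of $\mathcal P(\theta A)$. Given the exploration, it contains a clause $\neg\ell_u\vee\neg\ell_v$ with $u,v\in X$ with probability
$$1-e^{-\theta H/4}\ge\frac\theta4(1-e^{-H}).$$
Such a clause makes $\ell_x$ fail. Thus each literal of $x$ fails with probability at least $\theta^2/8$. The two failure events are increasing in the independent clause counts, so by Harris's inequality they are positively correlated. ◇

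### 4.2 From one variable to the whole formula.

A large spectral radius may be caused by a few variables, in which case the formula can still be satisfiable with constant probability. The next lemma shows that this is the only way it can happen.

**Lemma F** *For all $\theta,\eta\in(0,1]$ there is $K$ with the following property. If $\rho(A\setminus S)\ge(1+\theta)^2$ for every set $S$ of at most $K$ variables, then $\mathcal P((1+2\theta)A)$ is satisfiable with probability less than $\eta/2$.*

**Proof:** Choose positive integers $M$ and $t$, and then $k$, such that
$$\frac{64}{\theta^2M^2}<\frac\eta4,\qquad\Big(1-\frac{\theta^4}{64}\Big)^t<\frac\eta4,\qquad 2t(M+1)\sqrt{2/k}\le\frac\theta4.\tag{5}$$
Put $K=k^2$. We use two claims, proved afterwards. For a set $X$, write $f(X)=\sum_{v\in X}f(v)$.

**Claim A** *There is a vector $f\ge0$ with $\|f\|_2=1$, $\|f\|_\infty\le\sqrt{2/k}$ and $Af\ge f$, such that $\rho(A\setminus T)\ge1+\theta$ whenever $\sum_{v\in T}f(v)^2\le\theta/4$.*

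**Claim B** *Suppose that, in a fixed formula, a literal $\ell$ reaches one literal of each variable in a set $X$ with $f(X)\ge M$. After an independent copy of $\mathcal P(\theta A)$ is added, $\ell$ fails with probability at least $1-32/(\theta^2M^2)$.*

We perform $t$ trials on $\mathcal P((1+\theta)A)$. We maintain a set $T$ of used variables, initially empty, and each trial works in the subformula induced on $V\setminus T$.

In a trial, take the variable $x$ given by Lemma E for $A\setminus T$. Explore the implications of $x$, querying one possible clause at a time. Stop as soon as $x$ fails, or the reached variables have total $f$-weight at least $M$, or no implication remains to be explored. In the first two cases call $x$ *doomed*. Do the same for $\neg x$. The trial succeeds if both literals are doomed. Finally, add all variables reached in the two explorations to $T$.

Each exploration reaches a set of $f$-weight at most $M+1$. By (5), throughout the trials
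$$\sum_{v\in T}f(v)^2\le\|f\|_\infty f(T)\le\theta/4.$$
So Claim A ensures that Lemma E always applies.

Every queried clause contains a variable that is then placed in $T$. Given the history before a trial, the subformula induced on $V\setminus T$ is therefore distributed as $\mathcal P((1+\theta)(A\setminus T))$. A literal that fails in this subformula is doomed. Hence each trial succeeds with conditional probability at least $\theta^4/64$, and all trials are unsuccessful with probability less than $\eta/4$.

If some trial succeeds, add an independent copy of $\mathcal P(\theta A)$. By Claim B and a union bound, both literals of the first successful trial fail in the union, except with probability less than $\eta/4$. The union is then unsatisfiable. ◇

It remains to prove the two claims.

**Proof of Claim A:** Put $S_0=\emptyset$. For $i=1,\dots,k$, let $f_i\ge0$ be a unit eigenvector of $A\setminus S_{i-1}$ for its spectral radius $\rho_i$, extended by zero. Put
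$$S_i=S_{i-1}\cup\{v:f_i(v)^2>1/k\}.$$
Then $|S_i|\le ik\le K$, so every $\rho_i\ge(1+\theta)^2$. Define
$$f(v)=\Big(\frac1k\sum_{i=1}^kf_i(v)^2\Big)^{1/2}.$$
This is a unit vector. For each $v$, at most one index $i$ has $f_i(v)^2>1/k$, so $f(v)^2\le2/k$. Each $f_i$ satisfies $Af_i\ge f_i$. The triangle inequality in $\mathbb R^k$ therefore gives
$$(Af)(u)\ge\Big(\frac1k\sum_i(Af_i)(u)^2\Big)^{1/2}\ge f(u).$$

Suppose that $\sum_{v\in T}f(v)^2\le\theta/4$. Then the same inequality holds for some $f_i$. Let $h$ be $f_i$ with its entries in $T$ set to zero. Since $f_i(v)(Af_i)(v)=\rho_if_i(v)^2$ for every $v$,
$$h^{\top}Ah\ge\rho_i\Big(1-2\sum_{v\in T}f_i(v)^2\Big)\ge(1+\theta)^2(1-\theta/2)\ge1+\theta.$$
As $\|h\|_2\le1$, we conclude that $\rho(A\setminus T)\ge1+\theta$. ◇

**Proof of Claim B:** Let $\ell_u$, $u\in X$, be the reached literals. Allot each new clause to one of its two variables, uniformly and independently. For a variable $w$, the number of clauses $\neg\ell_u\vee w$ with $u\in X$ that are allotted to $w$ is Poisson with mean
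$$z_w=\frac\theta4(A\mathbf 1_X)(w).$$
The same holds with $\neg w$ in place of $w$, and all these counts are independent. If both counts are positive for some $w$, then $\ell$ fails.

For $z\ge0$,
$$\frac1{1-(1-e^{-z})^2}=1+\frac{(e^z-1)^2}{2e^z-1}\ge1+\frac{(e^z-1)^2}{2e^z}=\cosh z\ge1+\frac{z^2}2.$$
So the probability that $\ell$ does not fail is at most
$$\prod_w(1+z_w^2/2)^{-1}\le\frac{2}{\sum_wz_w^2}=\frac{32}{\theta^2\|A\mathbf 1_X\|_2^2}.$$
Finally, $\|A\mathbf 1_X\|_2\ge f^\top A\mathbf 1_X\ge f(X)\ge M$. ◇

### 4.3 Counting the paths - How to prove Theorem B.

**Proof of Theorem B:** Put $A_{uv}=m\,\mathcal D(\{u,v\})/2$. The formula $\mathcal P((1+\delta)A)$ is distributed as $F(\mathcal D,m')$ with $m'\sim\mathrm{Po}((1+\delta)m)$. A Poisson variable with integer mean has that mean as a median, so $\Pr[m'\le\lceil(1+\delta)m\rceil]\ge1/2$. Hence
$$\Pr[\mathcal P((1+\delta)A)\text{ is satisfiable}]\ge\eta/2.\tag{6}$$

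A satisfiable formula omits one of the four clauses on each pair. Thus (6) gives $4e^{-A_{uv}/2}\ge\eta/2$, that is,
$$A_{uv}\le2\log(8/\eta).\tag{7}$$
Summing over the pairs shows that $m=O(n^2)$.

Define $\theta$ by $(1+\theta)^5=1+\delta$, and let $K$ be given by Lemma F. We have $(1+2\theta)(1+\theta)^3\le1+\delta$. By (6), the hypothesis of Lemma F must therefore be false for the matrix $(1+\theta)^3A$. So there is a set $S$ with
$$|S|\le K,\qquad\rho(A\setminus S)<(1+\theta)^{-1}.$$
Put $\gamma=(1+\theta)^{-1/2}$ and $A'=A/\gamma$. Then $\rho(A'\setminus S)\le\gamma$.

For distinct $v_0,\dots,v_j$, the expected number of paths of $G$ with this vertex sequence is at most $m^j\prod_i\mathcal D(\{v_{i-1},v_i\})=2^j\prod_iA_{v_{i-1}v_i}$. Therefore
$$E[\Lambda_\gamma(G)]\le\sum_{j\ge0}\ \sum_{v_0,\dots,v_j\text{ distinct}}\ \prod_{i=1}^jA'_{v_{i-1}v_i}.\tag{8}$$

Cut each sequence in (8) at its vertices in $S$. There are at most $(K+1)^K$ choices for the ordered list of these vertices. At most $2K$ edges touch them, and by (7) each has weight at most $Q=2\gamma^{-1}\log(8/\eta)$, where $Q\ge1$. What remains consists of at most $K+1$ possibly empty walks outside $S$. The total weight of all nonempty walks outside $S$ is
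$$\sum_{j\ge0}\mathbf 1^\top(A'\setminus S)^j\mathbf 1\le\frac n{1-\gamma}.$$
It follows that
$$E[\Lambda_\gamma(G)]\le(K+1)^KQ^{2K}\Big(1+\frac n{1-\gamma}\Big)^{K+1}.$$
Since $n\ge2$, this is at most $n^{C_0}$ for a constant $C_0$ depending only on $\delta$ and $\eta$. ◇

## 5 Properties of the algorithms

We first prove accuracy, which holds for every input.

**Proof of Theorem D:** Assume that $Z(\Phi)>0$. In $\Phi^*$, the assignments that violate a hard clause of $\Phi$ have total weight at most
$$2^nb^*\prod_x\max_\xi a_x(\xi)=2^{-n-2}\prod_x\min_\xi a_x(\xi)\prod_{c:\,b_c>0}b_c\le2^{-n-2}Z(\Phi).$$
All other assignments keep their weight. Hence
$$Z(\Phi)\le Z(\Phi^*)\le(1+2^{-n-2})Z(\Phi).\tag{9}$$

In $\Phi_{t,\xi}$, assignments with $x_t=\xi$ have the same weights as in $\Phi_t$. Setting $x_t=1-\xi$ satisfies every remaining clause at $x_t$, so those assignments have the weights of $\Phi_{t-1}$ multiplied by $a_{x_t}(1-\xi)$. Consequently
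$$r_{t,\xi}=\frac{Z(\Phi_t)\,\mu_{\Phi_t}(x_t=\xi)}{Z(\Phi_{t-1})},$$
which proves (3).

Count stops by level $n$. If $\varepsilon<2^{-n}$ it is exact. Otherwise (9) and the stopping rule give
$$\frac{Z(\Phi)}{1+\varepsilon/2}\le z\le(1+\varepsilon/4)Z(\Phi).$$

For Sample, we show by induction that $\sigma$ has distribution $\mu_{\Phi_t}$ after iteration $t$. The value $\xi$ is independent of the current assignment, and by (3) it has the correct marginal. Given $\xi$, the extended assignment has distribution $\mu_{\Phi_{t,\xi}}(\cdot\mid x_t=1-\xi)$. By Lemma C, Flip transforms this into
$$\mu_{\Phi_{t,\xi}}(\cdot\mid x_t=\xi)=\mu_{\Phi_t}(\cdot\mid x_t=\xi).$$
Thus each attempt produces a sample from $\mu_{\Phi^*}$. By (9), it is accepted with probability at least $1/2$. Given acceptance, it has distribution $\mu_\Phi$. ◇

We next bound the running time.

**Proof of Theorem E:** Write $\Lambda=\Lambda_\gamma(G)$. The formula $\Phi^*$ has random signs, and its penalties are at least $e^{-B}$ with $B=O(s)$. It is defined whether or not the hard clauses are satisfiable, so we do not condition on satisfiability. Put
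$$N=\sum_{t,\xi}N(\Phi_{t,\xi},x_t),\qquad U_L=\sum_{t,\xi}U_L(\Phi_{t,\xi},x_t).$$

Given the signs of the occurrences of $x_t$, the graph of $\Phi_{t,\xi}$ is a fixed subgraph of $G$, and its other signs are independent and uniform. Lemma D therefore gives $E[N]\le2\Lambda$. Since $P_j(G)=0$ for $j\ge n$, it also gives
$$E\Big[\sum_{L\ge1}\gamma^{-L}U_L\Big]\le4B\sum_j2^{-j}P_j(G)\sum_{L=1}^j\gamma^{-L}\le4Bn\Lambda.$$
By Markov's inequality, with probability at least $1-1/n$,
$$N\le4n\Lambda\qquad\text{and}\qquad U_L\le8Bn^2\Lambda\gamma^L\quad\text{for all }L\ge1.\tag{10}$$
Fix signs for which (10) holds. We may assume that $Z(\Phi)>0$, since otherwise both algorithms stop after the initial test.

*The cost of an enclosure.* Every formula encountered has a subgraph of $G$ as its graph. Computing a level-$L$ enclosure therefore takes at most $\sum_{j<L}P_j(G)\le2^L\Lambda$ recursive calls. Each activity encountered is an original activity multiplied by at most $m$ penalties, so it has bit length polynomial in $s$.

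Represent each endpoint as a ratio of integers, and measure its length by the longer of the two. Applying $g_b^\pm$ adds $O(s)$ to this length, and multiplication adds lengths. Hence an endpoint has length at most a polynomial in $s$ times the number of calls that produced it. An enclosure thus costs $(s2^L\Lambda)^{O(1)}$ bit operations.

*Count.* If $\varepsilon<2^{-n}$, enumeration takes time polynomial in $s/\varepsilon$. Otherwise, at level $L$,
$$\log(z'/z)\le\sum_{t,\xi}W_L(\Phi_{t,\xi},x_t)\le U_L.$$
The algorithm has stopped once $U_L\le\varepsilon/4$. By (10), this happens for some
$$L=O\Big(\frac{\log(s\Lambda/\varepsilon)}{1-\gamma}\Big).\tag{11}$$
This gives the stated bound.

*Sample.* Consider one attempt. A coin is undecided after level $L$ with probability at most the length of the interval enclosing its bias, plus $2^{1-L}$.

On $[b_i,1]$, both $1-b_i/g$ and $1-g$ are $1$-Lipschitz functions of $\log g$. So the interval lengths for the coins tossed directly by one call $\mathrm{Flip}(\Psi,y,\cdot)$ sum to at most $W_L(\Psi,y)$. There are at most $m$ such coins. Similarly, the interval for the coin that chooses $\xi$ in iteration $t$ has length at most $\sum_\xi W_L(\Phi_{t,\xi},x_t)$.

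By the proof of Theorem D, each call made by Sample satisfies the hypothesis of Lemma C. Hence the expected total number of calls in the attempt is at most $N$, and the expected number of coins undecided after level $L$ is at most
$$2U_L+2^{1-L}(n+mN).\tag{12}$$

Let $r=\lceil\log_2(2/\varepsilon)\rceil$. By (10) and $\gamma\ge1/2$, we can choose $L$ as in (11) so that (12) is at most $\varepsilon/(4r)$. Each of the following events then has the indicated probability.

- More than $r$ attempts are needed: at most $\varepsilon/2$.
- Some coin in the first $r$ attempts goes beyond level $L$: at most $\varepsilon/4$.
- The first $r$ attempts make more than $4rN/\varepsilon$ calls to Flip: at most $\varepsilon/4$.

If none of them occurs, the running time is $(s2^L\Lambda/\varepsilon)^{O(1)}$, which is at most $T(\varepsilon)$ for a suitable absolute constant $c$. ◇

**Proof of Theorem A:** Take $\gamma$ and $C_0$ from Theorem B. By Markov's inequality, $\Lambda_\gamma(G)\le n^{C_0+1}$ with probability at least $1-1/n$. Given the list of pairs drawn from $\mathcal D$, the formula has random signs. Theorem E and $n\le s$ complete the proof. ◇

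**Proof of Corollary A:** For $F(n,m)$,
$$E[P_j(G)]\le n(n-1)^j\Big(m\Big/\binom n2\Big)^j\le n(2\alpha)^j.$$
With $\gamma=(1+\alpha)/2$, this gives $E[\Lambda_\gamma(G)]\le2n/(1-\alpha)$. Thus $\Lambda_\gamma(G)\le n^2$ w.h.p. Apply Theorems D and E, stopping Sample after $T(\varepsilon)$ steps and returning any solution if it has not finished. ◇

**Proof of Corollary B:** If setting $x=\xi$ costs $h_x(\xi)$, put $a_x(\xi)=4^{-nh_x(\xi)}$ and keep all clauses hard. The input length is polynomial in $n$. A solution that is not optimal has at most $4^{-n}$ times the weight of an optimal one. So, if the formula is satisfiable, a sample from $\mu_\Phi$ is optimal with probability at least $1-2^{-n}$. Apply Theorems A and D with $\varepsilon=1/n$. ◇
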